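# Energy Transport in the FPU-β Chain with Weak Friction: the Kinetic Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Fermi–Pasta–Ulam chain in thermal equilibrium, with quartic anharmonicity $\lambda$ and Langevin friction $\gamma\lambda^2$. For every $\gamma>0$ we prove that, on the space-time scale $\lambda^{-2}$, the covariance of the Wigner function follows Peierls' linearized Boltzmann equation with the four-phonon collision operator. The kinetic time may be arbitrarily long, and the friction contributes only the factor $e^{-\gamma t}$. If $\gamma\to0$ afterwards, the energy current correlation converges to the function predicted by kinetic theory, which decays as $t^{-3/5}$.

## 1. Introduction

The FPU-β chain has the Hamiltonian
$$
H=\sum_x\big\{\tfrac12p_x^2+V(q_{x+1}-q_x)\big\},\qquad V(r)=\tfrac12r^2+\tfrac\lambda4r^4 .
$$
According to Peierls [16], for small $\lambda$ its energy is carried by phonons which collide at a rate of order $\lambda^2$. Close to equilibrium their spectral density should satisfy
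$$
\partial_tW+v\,\partial_xW=-\mathcal CW, \tag{1}
$$
where $\mathcal C$ is the linearized four-phonon collision operator.

Equation (1) is well understood. Pereverzev [17] argued, and Lukkarinen and Spohn [13] proved, that it yields a $t^{-3/5}$ decay of the energy current correlation. Its fractional diffusion limit is obtained in [15]. That (1) describes the chain has remained a conjecture, see [1, 13] and the review [10].

Basile, Olla and Spohn [2] obtained a transport equation for a *harmonic* chain, in which a weak noise takes the place of the anharmonicity and produces the collisions. For nonlinear waves, the kinetic time has been reached in higher dimensions. Lukkarinen and Spohn [14] treat field correlations of a lattice Schrödinger equation in $d\ge4$. Deng and Hani [7, 8] treat the continuum Schrödinger equation in $d\ge3$, and Staffilani and Tran [18] a multidimensional three-wave system with phase noise. For the deterministic FPU-β chain, Vassilev and Wu [19] justify kinetic theory on times shorter than the kinetic time by a power of the coupling.

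Here we derive (1) for the equilibrium correlations of the anharmonic chain, for all kinetic times. As in [2] there is a noise of order $\varepsilon\gamma$, now with $\varepsilon=\lambda^2$. The collision operator, however, comes entirely from the quartic force, and $\gamma>0$ may be as small as one likes. We do not treat $\gamma=0$.

The obstacle specific to one dimension is the family of trivial resonances, in which two phonons nearly keep their wave numbers. They do not appear in $\mathcal C$, but they make the perturbation series diverge logarithmically at the kinetic time. We never solve this part of the dynamics. We use only that it conserves a signed number of phonons near each wave number, which we call charge. The other collisions create charges, and we show that these never recombine. The noise is used to bound the polynomial degree of an evolving observable and the number of charges.

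Several tools are borrowed. The expansion of a generator in Wiener chaos follows [5, 12]. Error control through the invariant measure is as in [3, 14]. The second-order time step is Davie's scheme [6]. Section 4.3 adapts a Gaussian rotation argument used by Kane [11] for polynomial threshold functions.

Sections 2 and 3 give the model and the theorem, which is proved in Section 4. Section 5 concerns the energy current. Two elementary lemmas are proved in the appendix.

## 2. The model

The chain is a ring of $L$ particles with stretches $r_x$ and momenta $p_x$. With $\varepsilon=\lambda^2$ and independent Wiener processes $B_x$,
$$
\begin{aligned}
dr_x&=(p_{x+1}-p_x)\,ds,\\
dp_x&=\big(V'(r_x)-V'(r_{x-1})\big)ds-\varepsilon\gamma\,p_x\,ds+\sqrt{2\varepsilon\gamma}\,dB_x .
\end{aligned}\tag{2}
$$
The process starts from its invariant measure $\mu\propto\prod_xe^{-V(r_x)-p_x^2/2}dr_xdp_x$. A change of temperature only rescales $\lambda$. We assume that
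$$
\lambda^{-3}\le L\le\lambda^{-b}
$$
for some fixed $b\ge 3$. Thus the ring is much longer than the kinetic length $\varepsilon^{-1}$.

We interleave the variables as $w_{2x}=r_x$ and $w_{2x-1}=p_x$, and set
$$
\hat w(\vartheta)=(2L)^{-1/2}\sum_ne^{-in\vartheta}w_n,\qquad \vartheta\in\tfrac\pi L\mathbb Z\subset\mathbb T=\mathbb R/2\pi\mathbb Z .
$$
The harmonic flow multiplies $\hat w(\vartheta)$ by $e^{is\omega(\vartheta)}$, where $\omega(\vartheta)=2\sin\vartheta$. For $0<\vartheta<\pi$, $|\hat w(\vartheta)|^2$ is the energy of the normal mode with wave number $-2\vartheta$ and velocity $v(\vartheta)=-\cos\vartheta$. Functions of the wave number are thus even functions of $\vartheta$. Integrals over $\mathbb T$ and the scalar product of $L^2(\mathbb T)$ refer to the normalized measure.

## 3. Wigner distribution and the phonon Boltzmann equation

For an even function $f$ and $K\in\frac\pi L\mathbb Z$, let $W^\varepsilon_t(f,K)$ be the value at time $s=t/\varepsilon$ of
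$$
\frac1{2\sqrt L}\sum_\vartheta f(\vartheta)\,\hat w(\vartheta+K)\,\hat w(-\vartheta),
$$
minus its mean. This is the fluctuation of the Wigner function, tested with $f$ and Fourier transformed in space at the macroscopic wave number $2K/\varepsilon$.

Four angles form a *normal* quadruple if $\vartheta_0+\vartheta_1+\vartheta_2+\vartheta_3=0$, and an *umklapp* quadruple if their sum is $\pi$. We write
$$
\Delta=\sum_i\omega(\vartheta_i),\qquad \Delta_f=\sum_i\omega(\vartheta_i)f(\vartheta_i).
$$
The collision operator is
$$
\mathcal Cf(\vartheta_0)=3\pi\,\omega(\vartheta_0)\int_{\mathbb T^2}\delta(\Delta)\,\Delta_f\;d\vartheta_1d\vartheta_2,\qquad \vartheta_3=\pi-\vartheta_0-\vartheta_1-\vartheta_2 . \tag{3}
$$
Its quadratic form is $\frac{3\pi}4\int\delta(\Delta)|\Delta_f|^2$. By Lemma 6 it is bounded and non-negative on the even functions in $L^2(\mathbb T)$. Written in wave numbers, it is the operator of [13], up to a positive constant due to the choice of units.

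**Theorem 1.** *Let $\gamma>0$ and $\tau<\infty$, and let $f,g$ be continuous and even. Let $\lambda\to0$ with $2K/\varepsilon\to q\in\mathbb R$. Then, uniformly in $t\in[0,\tau]$,*
$$
\mathbb E\big[\,\overline{W_0^\varepsilon(f,K)}\;W^\varepsilon_t(g,K)\big]\longrightarrow e^{-\gamma t}\big\langle f,e^{-t(iqv+\mathcal C)}g\big\rangle .
$$

## 4. Proof of Theorem 1

### 4.1. The generator in Fock space

Let $\partial_n=\partial/\partial w_n$, with adjoint $\partial_n^*$ in $L^2(\mu)$. The generator of (2) is $\mathcal A-\varepsilon\gamma\sum_{n\text{ odd}}\partial_n^*\partial_n$, where $\mathcal A=\sum_n(\partial^*_{n+1}-\partial^*_{n-1})\partial_n$. Until Section 4.8 we work instead with
$$
\mathcal L=\mathcal A-\tfrac12\varepsilon\gamma\sum_n\partial_n^*\partial_n .
$$
Its semigroup $P_s$ is a contraction on every $L^p(\mu)$.

Write $w_n=z_n$ for odd $n$ and $w_n=\mathsf T(z_n)$ for even $n$, where $\mathsf T$ is increasing and the $z_n$ are independent standard Gaussians. Then $L^2(\mu)$ is a Fock space with annihilation operators $a_n=\partial/\partial z_n$. The number operator $N=\sum a_n^*a_n$ is the Hermite degree. For even $n$ we have $\partial_n=m(z_n)a_n$, and by Lemma 7
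$$
1\le m(z)=1+\tfrac32\lambda+\tfrac34\lambda(z^2-1)+\lambda^2m_2(z)+\cdots .
$$

Put $a^*_\vartheta=(2L)^{-1/2}\sum_ne^{-in\vartheta}a_n^*$. A *vertex* of type $j\to j'$, with $j,j'\ge1$, is an operator
$$
(2L)^{1-(j+j')/2}\sum \mathsf b\;a^*\cdots a^*\,a\cdots a
$$
with $j$ incoming and $j'$ outgoing legs. The *symbol* $\mathsf b$ is a function of their angles. An incoming leg $a_\vartheta$ is assigned the angle $-\vartheta$. With this convention the angles add up to $0$ or $\pi$, and $\Delta$ is the sum of their frequencies.

On polynomials of degree at most $M$, the norm of a vertex is at most $CM^C$ times the norm of its kernel. We estimate the latter at fixed total angle, by the Hilbert–Schmidt norm or by Schur's test.

Inserting the expansion of $m$ gives
$$
\mathcal L=\mathcal L_0+\lambda A+\lambda^2A'-\tfrac12\varepsilon\gamma N+\mathcal R,\qquad \mathcal L_0=ic_\lambda\sum_\vartheta\omega(\vartheta)a^*_\vartheta a_\vartheta , \tag{4}
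$$
with $c_\lambda=1+\frac32\lambda$. The operators $A,A'$ are antisymmetric finite sums of vertices with smooth bounded symbols. On degree at most $M$ we have $\|\mathcal R\|\le C\lambda^3M^C$. Indeed, the polynomial terms of $m$ give vertices, and we expand far enough for the remainder to absorb a factor $L$.

With $d_n=a_{n+1}-a_{n-1}$,
$$
A=\tfrac34\sum_{n\text{ even}}\big[d_n^*(z_n^2-1)a_n-a_n^*(z_n^2-1)d_n\big].
$$
If $E$ is the total incoming frequency, the symbols of $A$ are
$$
\mathsf b_{1\to3}=\tfrac i2\big(E+\tfrac14\Delta\big),\qquad \mathsf b_{2\to2}=\tfrac{3i}4\big(E+\tfrac12\Delta\big). \tag{5}
$$
The $3\to1$ part is minus the adjoint of the $1\to3$ part.

Finally, set
$$
F_f=\frac1{2\sqrt L}\sum_\vartheta f(\vartheta)\,a^*_{\vartheta+K}a^*_{-\vartheta}1 .
$$
The observable $W_0^\varepsilon(f,K)$ is a quadratic form in independent centered variables, with Hilbert–Schmidt norm $O(\|f\|_\infty)$. Hence it differs from $F_f$ by $O(\lambda\|f\|_\infty)$ in $L^2$. It suffices to study $\langle F_f,\psi_{t/\varepsilon}\rangle$, where $\psi_s=P_sF_g$, for smooth $f,g$.

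### 4.2. Time integrals of vertices

Write $B(s)=e^{-s\mathcal L_0}Be^{s\mathcal L_0}$. All time intervals below have length $O(\varepsilon^{-1})$. The *size* of a family of operators is
$$
[B]=\sup_I|I|^{-1/2}\Big\|\int_IB(s)\,ds\Big\| .
$$

Integration over $I$ multiplies a symbol by a factor bounded by $CD_{|I|}$, where $D_T=\min(T,|\Delta|^{-1})$. Since $L\ge\lambda^{-3}$, the function $D_{|I|}$ changes by a bounded factor across a lattice cell. We may therefore estimate sums by integrals.

Two legs with angles $Q/2\pm u$ have total frequency $4\sin(Q/2)\cos u$. With all other variables fixed, it follows that
$$
|\{u:|\Delta|\le e\}|\le C\big(e/|\sin(Q/2)|\big)^{1/2}. \tag{6}
$$

**Lemma 2.** *(a) On degree at most $M$, $[A]\le CM^C\log(1/\lambda)$. The same holds if the symbols are multiplied by bounded functions.*

*(b) If the norms $\|B_i(s)\|$ are bounded by a power of $1/\lambda$, then on an interval of length $T$*
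$$
\Big\|\int_{s_1<\dots<s_k}B_k(s_k)\cdots B_1(s_1)\Big\|\le C\log^{k-1}(1/\lambda)\,T^{k/2}\prod_i[B_i]+\lambda^R .
$$
*Here $R$ is arbitrary and $C$ depends on $k,R$.*

*Proof.* (a) The term $\Delta$ in (5) contributes at most $C\min(1,|I|)$. For the $1\to3$ vertex, $|E|=2|\sin\vartheta_0|$ with $\vartheta_0$ the incoming leg. Lemma 6(i),(iii) gives $\int E^2D_{|I|}^2\le C|I|\log(1/\lambda)$.

For the $2\to2$ vertex, $|E|\le4|\sin(Q/2)|+|\Delta|$, where $Q$ is the total angle of either side. By (6), $|\sin(Q/2)|\int D_{|I|}\,du\le C|I|^{1/2}$. Schur's test applies.

(b) Bisect the interval. The integral is the sum of the integrals over the two halves and of products of integrals of lower order. Argue by induction on $k\ge2$. At the $j$-th level of bisection the products contribute a factor $2^j(2^{-j}T)^{k/2}\le T^{k/2}$. After $C\log(1/\lambda)$ levels, the remaining integrals add up to less than $\lambda^R$. ∎

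Suppose that $M^C\varepsilon T$ is bounded by a positive power of $\lambda$. By Lemma 2, a finite Dyson sum then solves $\partial_su=\mathcal Lu$ on $[0,T]$, for data of degree at most $M$, with a residual smaller than any prescribed power of $\lambda$. Since $P_s$ is a contraction, it approximates $P_su$ to any prescribed power as well.

### 4.3. A bound on the degree

**Proposition 3.** *For every $\delta>0$ and all small $\lambda$,*
$$
\sup_{s\le(\tau+1)/\varepsilon}\|1_{N>\lambda^{-7\delta}}\,\psi_s\|\le\lambda^{10}.
$$

*Proof.* Let $T_0=\lambda^{\delta-2}$ and $M_1=\lceil\lambda^{-2\delta}\rceil$, and fix a large $R$.

*Step 1: up to time $T_0$ the flow is almost a polynomial.* Let $u$ be a polynomial of bounded degree. Expand $m$ to high order and let $u_s$ be a finite Dyson sum for $P_su$. Then $u_s$ has bounded degree and norm at most $C\|u\|$. By Itô's formula and stationarity,
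$$
u(z(s))=u_s(z(0))+\sqrt{\varepsilon\gamma}\sum_n\int_0^s(\partial_nu_{s-s'})(z(s'))\,dB_n(s'),
$$
up to $\|u\|$ times an arbitrarily high power of $\lambda$ in $L^2$.

To the same accuracy the integrands are polynomials of bounded degree. The stochastic integral has norm at most $C\lambda^{\delta/2}\|u\|$. We apply the formula to the integrands, and repeat a finite number of times. This gives a vector $\Phi$ such that
$$
\mathbb E|z(s)-\Phi|^2\le\lambda^{4R}.
$$
Its components lie in the Wiener chaos of order at most $D=D(R,\delta,b)$ of the Gaussian input $\Omega=(z(0),B)$.

*Step 2: rotation.* Let $u$ have degree at most $M_1$ and norm at most one. Put $G=u(z(s))$ and $G'=u(\Phi)$. The event $|z(s)-\Phi|\le\lambda^R$ has probability at least $1-\lambda^{2R}$. On this event $G-G'$ has $L^2$ norm at most $C\lambda^RM_1^{1/2}$, by Taylor's formula and $\|\nabla^ju\|\le M_1^{j/2}$.

Let $\Omega_\theta=\Omega\cos\theta+\Omega'\sin\theta$, with $\Omega'$ an independent copy. Then $G'(\Omega_\theta)$ is a trigonometric polynomial in $\theta$ of degree at most $n=DM_1$. Interpolation with the Dirichlet kernel gives
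$$
G'(\Omega)=\sum_{j=0}^{2n+1}c_jG'(\Omega_{\theta_j}),\qquad\theta_j=\frac{(2j+1)\pi}{2n+2},\quad|c_j|\le1 .
$$
Each $\Omega_{\theta_j}$ has the law of $\Omega$. We use the bound on $G-G'$ when the event holds for all these inputs, and the Schwarz inequality for $G$ otherwise. Thus $G$ satisfies the same identity up to $Cn^2\lambda^R$ in $L^1$. Conditioning on $z(0)$ and using Mehler's formula,
$$
\|\mathsf q(N)P_su\|_1\le Cn^2\lambda^R,\qquad \mathsf q(N)=1-\sum_jc_j(\cos\theta_j)^N. \tag{7}
$$
The operator $\mathsf q(N)$ has norm at most $2n+3$ on every $L^p$. Moreover $|\mathsf q(N)|\ge\frac12$ for $N\ge n^3$.

*Step 3: dissipation.* Since $m\ge1$, the energy inequality gives
$$
\varepsilon\gamma\int_0^\infty\langle P_su,NP_su\rangle\,ds\le\|u\|^2 .
$$
For any $u$ and any integer $k$ there is therefore a time $s'\le T_0/k$ with
$$
\|1_{N>M_1}P_{s'}u\|^2\le k\gamma^{-1}\lambda^\delta\|u\|^2 .
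$$
For $s>T_0$, apply this to $\psi_{s-T_0}$, then to the part of high degree just obtained, and so on, $k$ times. This writes $\psi_s$ as a sum of $k$ terms to which (7) applies and a remainder of norm $O(\lambda^{k\delta/2})$. For $s\le T_0$, (7) applies directly.

Hence $\|\mathsf q(N)\psi_s\|_1$ can be made smaller than any prescribed power of $\lambda$. Also $\|\mathsf q(N)\psi_s\|_4\le Cn\|F_g\|_4\le Cn$. The proposition follows from $\|\cdot\|_2\le\|\cdot\|_1^{1/3}\|\cdot\|_4^{2/3}$. ∎

By a diagonal argument we fix $M=\lambda^{-o(1)}$ such that $\|1_{N>M}\psi_s\|\le\lambda^{10}$. From now on operator norms refer to degree at most $M+O(1)$, and $\lesssim$ denotes an inequality up to a factor $\lambda^{-o(1)}$.

### 4.4. One time step

We use the scales
$$
\eta=\lambda^{1/400},\qquad \ell=\eta^3,\qquad\rho=\eta^{10},\qquad\kappa=\rho^4=\lambda^{1/10},\qquad h=\lambda^a .
$$
Here $a>0$ is so small that $\eta^{1/12}\le h^2$. One more condition on $a$ is imposed in Section 4.6. A term is called *negligible* if its norm is $\lesssim h^{3/2}$. By Lemma 2, we may discard any part of $\lambda A$ of size $\lesssim\lambda\eta^{1/12}$.

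Let $t_j=jh$ and $I_j=\varepsilon^{-1}[t_j,t_{j+1}-\ell]$, and put $T=|I_j|$. Write
$$
X[B]=\int_{I_j}B(s)\,ds,\qquad\mathbb X[B,B']=\iint_{s'<s\text{ in }I_j}B(s)B'(s')\,ds'ds .
$$
The gap of length $\ell/\varepsilon$ contributes $\lesssim\ell^{1/2}$ to the Dyson series. Therefore, up to negligible terms,
$$
U_j:=e^{-t_{j+1}\mathcal L_0/\varepsilon}P_{h/\varepsilon}\,e^{t_j\mathcal L_0/\varepsilon}=1+X[\lambda A]+\mathbb X[\lambda A,\lambda A]+X[\lambda^2A']-\tfrac12\gamma hN. \tag{8}
$$
We simplify this expression in three steps.

*Non-resonant terms.* Write $A=A_r+A_n$, where $A_r$ carries a smooth even cutoff, equal to one for $|\Delta|\le\kappa$ and supported in $|\Delta|\le2\kappa$. Then $A_n(s)=\frac d{ds}Y(s)$, where $Y$ is antisymmetric with symbols $O(\kappa^{-1})$. Integrate by parts and use $A_nY=\frac12[A_n,Y]+\frac12\frac d{ds}Y^2$. Up to boundary terms $\lesssim\lambda/\kappa$, this replaces $A$ in (8) by $A_r$, and $A'$ by
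$$
Z=A'+[A_r+\tfrac12A_n,\,Y].
$$
The operator $Z$ is an antisymmetric finite sum of vertices with symbols $O(\kappa^{-1})$, smooth on the scale $\kappa$. The same identity and Lemma 2 show that $\|X[\lambda^2Z]\|\lesssim h$.

*Reduction of $Z$.* If a vertex has at least three legs on one side, we integrate (6) over $Q$. Its contribution is then $\lesssim h\kappa^{-1}T^{-1/4}$. A $2\to2$ vertex contributes $\lesssim h\kappa^{-1}(T\lambda^{1/2})^{-1/4}$ where one side has total angle $|Q|\ge\lambda^{1/2}$. The $1\to1$ vertex $\vartheta\to\vartheta+\pi$ contributes $\lesssim\lambda^{3/2}/\kappa$ where $|\sin\vartheta|\ge\lambda^{1/2}$.

We remove these negligible parts by smooth symmetric cutoffs, and denote by $\mathcal Z$ what remains of $X[\lambda^2Z]$. It is antisymmetric and consists of $1\to1$ and $2\to2$ vertices. Its action on degrees one and two shows that their kernels have norm $\lesssim h$.

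*Umklapp terms of type $2\to2$.* Here $|\Delta|=4|\alpha\cos u\pm\alpha'\cos u'|$ with $\alpha^2+\alpha'^2=1$, and we may assume $0\le\alpha\le\alpha'$. Let $c$ be a small constant. If $|\Delta|\le2\kappa$ and $|\sin u'|\le c\rho$, then $\alpha'-\alpha$ and $1-|\cos u|$ are $O(c^2\rho^2)$. In that case all four angles lie within $\rho/4$ of $\frac\pi4\mathbb Z$.

We remove smoothly the part in which some angle is farther than $\rho/2$ from $\frac\pi4\mathbb Z$. On the support of the removed part, $|\sin u'|\ge c\rho$. Put $T'=\max(|I|,\kappa^{-1})$, so that $D_{|I|}\le C|I|D_{T'}/T'$ there. The two integrals in Schur's test satisfy
$$
\int D_{T'}\,du'\lesssim\rho^{-1},\qquad \int|\mathsf b|D_{T'}\,du\le CT'^{1/2}.
$$
So the removed part of $\lambda A_r$ has size $\lesssim\lambda\kappa^{1/4}\rho^{-1/2}=\lambda\rho^{1/2}$ and may be discarded.

We are left with
$$
B=B^0+B^++B^- .
$$
Here $B^+$ is the umklapp $1\to3$ part of $\lambda A_r$, and $B^-=-(B^+)^*$. The antisymmetric operator $B^0$ collects the normal vertices and the remaining $2\to2$ umklapp vertices. Up to negligible terms, $U_j$ equals
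$$
\mathcal V_j=1+X[B]+\mathbb X[B,B]+\mathcal Z-\tfrac12\gamma hN. \tag{9}
$$

### 4.5. Charges do not recombine

**Wave packets.** Let $\chi$ be a smooth bump function supported in $[-1,1]$. For $\xi=(y,\vartheta)$ with $y=\varepsilon n$, let $\varphi_\xi$ have Fourier coefficients proportional to $\chi((\vartheta'-\vartheta)/\lambda)e^{in\vartheta'}$. Here $n$ and $\vartheta$ run over all lattice values. With the proper normalization, $u\mapsto(\langle\varphi_\xi,u\rangle)_\xi$ is an isometry.

This embeds our Fock space in a larger one. The latter has an orthonormal basis indexed by *configurations*, that is, finite multisets of packets. We extend every vertex by means of its kernel. The extension intertwines with the embedding and obeys the same bounds. It leaves unchanged all packets other than its legs, which we call *spectators*.

A packet represents the line $t\mapsto y+2c_\lambda t\cos\vartheta$. Consider a matrix element of a vertex at time $t/\varepsilon$. Its angles obey the constraints of the vertex up to $O(\lambda)$. Suppose that two of its lines are more than $\lambda^{1/2}$ apart at time $t$. Then each summation by parts gains a factor $\lambda^{1/2}$, so the element is smaller than any power of $\lambda$. Since $L\le\lambda^{-b}$, we may set all such elements to zero.

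**Quiet moves.** Let $\bar\Xi$ be the configuration $\Xi$ with all angles reversed. A transition $\Xi\to\Xi'$ is *quiet* if the multiset $\Xi'\cup\bar\Xi$ can be partitioned into

- pairs with $|y-y'|+|\vartheta+\vartheta'|\le\rho$, and
- single packets whose angle is within $\rho$ of $\frac\pi4\mathbb Z$.

For a normal quadruple,
$$
|\Delta|=8\prod_{i=1}^3\Big|\sin\frac{\vartheta_0+\vartheta_i}2\Big| . \tag{10}
$$
If $|\Delta|\le3\kappa$, its legs therefore form two opposite pairs up to $C\kappa^{1/3}\ll\rho$. It follows that $B^0$ makes only quiet moves. So does $\mathcal Z$, by its construction. Moreover $F_g$ is, up to $O(\lambda^{10})$, supported on configurations which are one quiet move away from the empty one.

**Generic splittings.** Given a configuration, consider the points $|\vartheta|\in[0,\pi]$ of its packets, together with the multiples of $\pi/4$. Join points at distance at most $\rho^{3/4}$, and call the connected components *clusters*. A cluster is *special* if it contains a multiple of $\pi/4$. The *charge* of any other cluster is $\sum\operatorname{sgn}\vartheta$, summed over its packets.

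Let $n_*$ be the largest integer with $3^{4n_*+4}\le\eta^{-1/2}$, so that $n_*\asymp\log(1/\lambda)$.

The operator $B^+$ replaces a *mother* by three *daughters* with angles $\vartheta_1,\vartheta_2,\vartheta_3$. Put $\vartheta_0=\pi-\vartheta_1-\vartheta_2-\vartheta_3$. The daughters are *generic* if the following hold for $i=1,2,3$.

- **(g1)** $|\cos\vartheta_i-\cos\vartheta|\ge\eta$ whenever $\vartheta$ is the angle of another leg, the angle of a spectator, or a multiple of $\pi/4$.
- **(g2)** If $\alpha,\beta$ are angles of spectators and $|\sin\alpha|\ge\eta$, then every umklapp quadruple containing $\pm\vartheta_i,\pm\alpha,\pm\beta$ has $|\Delta|\ge\eta^2$.
- **(g3)** If the spectators have at most $4n_*+4$ clusters of non-zero charge, with left endpoints $\alpha_l$, then $\vartheta_i$ is at distance at least $\eta$, modulo $\pi$, from all sums $\sum_l\sigma_l\alpha_l$ with $\sigma_l\in\{-1,0,1\}$.

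For fixed mother and spectators, these conditions exclude little. In (g2),
$$
\tfrac12\Delta=\sin\alpha+\sin\beta+2\cos\tfrac{\alpha+\beta}2\,\sin\big(\vartheta_i+\tfrac{\alpha+\beta}2\big).
$$
If the cosine is at most $c\eta$ in modulus, then $|\Delta|\ge\eta$. Otherwise the excluded set has measure $O(\eta^{1/2})$.

Altogether, for non-generic daughters, either two of their cosines are within $\eta$ of each other, or one of their angles lies in a set of measure $\lesssim\eta^{1/2}$. This set consists of $\lesssim\eta^{-1/2}$ intervals, so it may be enlarged by the width of a packet.

We apply Lemma 6(ii) with $\beta=\eta^{1/3}$, for each configuration of spectators. The term $\Delta$ in (5) contributes only $\lambda\kappa^{1/2}$ to the size. Hence the non-generic part of $B^+$ has size $\lesssim\lambda\eta^{1/12}$. We discard it together with its adjoint, and keep the notation (9).

A transition made by $B^+(t/\varepsilon)$ is now called a *splitting at time $t$*, and its reverse a *merging*. A *history* is a sequence of at most $4(\tau+1)/h$ quiet moves and splittings, which starts from the empty configuration and never has more than $M+4$ packets. All times lie in $[0,\tau+1]$.

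**Lemma 4.** *Consider a history with at most $n_*+1$ splittings, all of which, except possibly the last move, occur at times $\le t-\ell$. Suppose that three packets of the final configuration can merge at time $t$. Then:*

1. *The last move is a splitting, and two of the merging packets are its daughters.*
2. *The angle of the third packet is within $\rho$ of one of the other two legs of this splitting.*
3. *The splitting followed by the merging is a quiet move.*

*Proof.* Take all points $|\vartheta|$ occurring in the history, and the multiples of $\pi/4$. There are $\lesssim h^{-1}$ of them. First join points at distance at most $\rho$. The components have diameter less than $\rho^{3/4}$, so each meets at most one cluster of the final configuration. Then join components which meet the same cluster. We call the resulting sets *classes*.

Classes have diameter at most $\rho^{1/2}=\eta^5$, and they induce on the final configuration exactly its clusters. We define special classes and charges as before. Three facts follow from the definitions.

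- A quiet move preserves the charge of every non-special class. It changes the dipole $\sum y\operatorname{sgn}\vartheta$ of such a class by $\lesssim\rho$.
- By (g1), each daughter is born alone in an empty, non-special class.
- At most $4n_*+4$ classes have non-zero charge.

By (g1), the merging packets are alone in three non-special classes $\mathfrak a,\mathfrak b,\mathfrak c$. These classes have charge $\pm1$. Hence there is a last splitting $S$ with a leg in one of them. After $S$ their charges do not change. There are three cases.

*No daughter of $S$ lies in $\mathfrak a,\mathfrak b,\mathfrak c$.* Then the mother lies in one of them, say $\mathfrak a$. Modulo $\pi$, and up to a sign and an error $O(\eta^5)$, the merging angle in $\mathfrak a$ is the sum of the angles of the daughters of $S$.

Consider one of these daughters. Either its class stays charged until the end, or there is a first later move which makes the charge zero. Such a move is a splitting whose mother is in that class. In this case we replace the angle by the signed sum of the three new daughters, and we continue in the same way.

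No splitting is used twice. Indeed, a second daughter can be born in a class only after the charge of the first has vanished. For the same reason, the procedure ends in distinct classes which are charged in the final configuration. None of them is $\mathfrak a,\mathfrak b,\mathfrak c$, by the choice of $S$. The accumulated error is $O(n_*\eta^5)<\eta$. This contradicts (g3) for the merging.

*Exactly one daughter lies in these classes*, say in $\mathfrak a$. Just after $S$, the classes $\mathfrak b,\mathfrak c$ are charged, so they contain spectators of $S$. Their angles $\alpha,\beta$ satisfy $|\sin\alpha|\ge\eta$, by (g1) for the merging. The merging quadruple has $|\Delta|\le3\kappa$. With suitable signs, the daughter, $\alpha$ and $\beta$ therefore belong to a quadruple with $|\Delta|\le C\eta^5$. This contradicts (g2) for $S$.

*At least two daughters lie in these classes.* Charges are conserved after $S$, and dipoles change by less than $\eta^5$ in total. So two merging packets have the same labels as two daughters, up to $\eta^5$. The velocities of the daughters differ by at least $\eta$. Their lines meet at the time of $S$, and are within $C\eta^5$ of each other at time $t$. As $\varepsilon L\to\infty$, the two times differ by at most $C\eta^4<\ell$. Thus $S$ is the last move, and assertion 1 follows.

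Let $\vartheta_1,\vartheta_2$ be the two common angles, $Q=\vartheta_1+\vartheta_2$, and let $\vartheta$ be the third merging angle. We have $|\cos(Q/2)|\ge c\eta^{1/2}$, since otherwise $|\Delta|$ would be close to $4|\sin\vartheta_1|\ge4\eta^{1/2}$. Subtracting the two resonance conditions,
$$
\cos(Q/2)\big[\sin(\vartheta+Q/2)-\sin(\vartheta_3+Q/2)\big]=O(\kappa).
$$
Hence $\vartheta$ equals $\vartheta_3$ or $\vartheta_0$ up to $C(\kappa/\eta)^{1/2}\ll\rho$. This is assertion 2.

The two vertices have two lines in common, so their space-time positions differ by $O(\lambda^{1/2}/\eta)$. All four of their lines thus agree up to $o(\rho)$, which gives assertion 3. ∎

### 4.6. The number of splittings

Let $\mathcal G_{j,n}$ be the span of the configurations with at most $M$ packets which are reached by a history of the following kind: it has at most $2j+1$ moves and at most $n$ splittings, all at times $\le t_j-\ell$. We abbreviate $X^+=X[B^+]$, $\mathbb X^{-+}=\mathbb X[B^-,B^+]$, and so on.

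For $\phi\in\mathcal G_{j,n_*}$ and $s,s'\in I_j$, Lemma 4 gives
$$
B^-(s)\phi=0,\qquad B^-(s)B^0(s')\phi=0 . \tag{11}
$$
Consequently $\mathcal V_j\phi=(V_0+V_1+V_2)\phi$, where
$$
\begin{gathered}
V_0=1+X^0+\mathbb X^{00}+\mathbb X^{-+}+\mathcal Z-\tfrac12\gamma hN,\\
V_1=X^++\mathbb X^{+0}+\mathbb X^{0+},\qquad V_2=\mathbb X^{++}.
\end{gathered}
$$
By assertion 3 of Lemma 4, $1_{N\le M}V_i$ maps $\mathcal G_{j,n}$ into $\mathcal G_{j+1,n+i}$ for $n\le n_*$.

We need one bound without any loss. For $\phi\in\mathcal G_{j,n_*}$,
$$
\|X^+\phi\|^2\le C_0h\,\langle\phi,N\phi\rangle , \tag{12}
$$
with an absolute constant $C_0$. To see this, let $\mathsf K$ be the kernel of $X^+$ before the restriction to generic daughters. By Lemma 6(i), $\|\mathsf K\|^2\le Ch$. Generic daughters occupy empty modes, so
$$
(X^+\phi)(\Xi)=\sum_{\xi_1,\xi_2,\xi_3\in\Xi\ \text{generic}}\ \sum_{\xi_0}\mathsf K(\xi_1,\xi_2,\xi_3;\xi_0)\,(a_{\xi_0}\phi)(\Xi\setminus\{\xi_1,\xi_2,\xi_3\}).
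$$
By assertions 1 and 2 of Lemma 4 and by (g1), at most six unordered triples contribute for each $\Xi$. The Schwarz inequality gives (12).

Now expand the square of the norm, for bounded $\zeta\in\mathbb C$. The operators $X^0$ and $\mathcal Z$ are antisymmetric, and
$$
2\operatorname{Re}\langle\phi,\mathbb X^{00}\phi\rangle=-\|X^0\phi\|^2,\qquad2\operatorname{Re}\langle\phi,\mathbb X^{-+}\phi\rangle=-\|X^+\phi\|^2 .
$$
The other cross terms of first and second order vanish by (11). Up to an error $\lesssim h^{3/2}\|\phi\|^2$, we obtain
$$
\|(V_0+\zeta V_1+\zeta^2V_2)\phi\|^2=\|\phi\|^2+(|\zeta|^2-1)\|X^+\phi\|^2-\gamma h\langle\phi,N\phi\rangle . \tag{13}
$$
By (12), the right side is at most $\|\phi\|^2$ when $|\zeta|^2=\nu:=1+\gamma/C_0$.

Let $\phi_{0,0}$ be the projection of $F_g$ on $\mathcal G_{0,0}$, and let all other $\phi_{0,n}$ vanish. Define
$$
\phi_{j+1,n}=1_{N\le M}\sum_{i=0}^2V_i\,\phi_{j,n-i}\quad(0\le n\le n_*),\qquad\phi_j=\sum_{n=0}^{n_*}\phi_{j,n}\in\mathcal G_{j,n_*},
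$$
where terms with negative index are zero.

Apply (13) to $\sum_n\zeta^n\phi_{j,n}$ and average over the circle $|\zeta|^2=\nu$. For $t_j\le\tau+h$ this gives
$$
\sum_n\nu^n\|\phi_{j,n}\|^2\le C .
$$
The bound also covers the terms $n=n_*+1,n_*+2$ which the recursion drops. These have norm at most $C\nu^{-n_*/2}$, a positive power of $\lambda$. We choose $a$ so small that $\nu^{-n_*/2}\le h^2$.

Since $B$ and $\mathcal Z$ are antisymmetric, $\mathcal V_j$ is a contraction up to a negligible error. By Proposition 3 and (9), the true solution obeys the recursion $u\mapsto1_{N\le M}\mathcal V_ju$ up to negligible errors. So does $\phi_j$. Summing over $O(h^{-1})$ steps,
$$
\big\|\phi_j-e^{-t_j\mathcal L_0/\varepsilon}\psi_{t_j/\varepsilon}\big\|\lesssim h^{1/2}. \tag{14}
$$

### 4.7. Identification of the collision operator

Fix a smooth even $f$. We first take $K=0$, so that $\mathcal L_0F_f=0$. By (5),
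$$
A_{1\to3}F_f=-\frac i{16L^{3/2}}\sum\tilde\Delta_f\;a^*_{\vartheta_0}a^*_{\vartheta_1}a^*_{\vartheta_2}a^*_{\vartheta_3}1,\qquad\tilde\Delta_f=\Delta_f-\tfrac14\Delta\sum_if(\vartheta_i). \tag{15}
$$
On normal quadruples, $\Delta_f$ is a smooth function of the three angles in (10), and it vanishes when one of the three sines does. Hence $|\tilde\Delta_f|\le C|\Delta|$ there. The amplitude of $A_{2\to2}F_f$ is also $O(|\Delta|)$, because $E=0$. Therefore
$$
\Big\|\int_IB^0(s)F_f\,ds\Big\|\lesssim\lambda\kappa^{1/2}|I|^{1/2}. \tag{16}
$$

Consider $\langle F_f,\mathcal V_j\phi_j\rangle$. Terms with $B^0$ on the left are negligible by (16) and Lemma 2. Terms with $B^+$ on the left vanish, since $B^-F_f=0$. By (11), we are left with
$$
\langle F_f,\phi_{j+1}-\phi_j\rangle=\langle F_f,(\mathbb X^{-+}+\mathcal Z-\gamma h)\phi_j\rangle+o(h). \tag{17}
$$
In (17) we restore, at negligible cost, the matrix elements discarded in Section 4.5. The adjoint operators then act on $F_f$ within the original Fock space.

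The component of $\mathcal ZF_f$ with total angle $\pi$ comes from $|\sin\vartheta|\le C\lambda^{1/2}$. Its norm is $\lesssim h\kappa^{-1}\lambda^{1/4}$, which is negligible. So only the component of $\phi_j$ of degree two and total angle $K$ enters (17). We write this component as $F_{g_j}$, and regard $g_j$ as a step function. The $g_j$ are bounded in $L^2(\mathbb T)$.

The reflection $n\mapsto-n$ fixes every $F_u$, and it changes the signs of $\mathcal L_0$, $B^+$ and $Z$. It follows that $\langle F_f,\mathcal ZF_u\rangle=0$, and that $\langle B^+(s)F_f,B^+(s')F_u\rangle$ is even in $s-s'$. Hence, by (15),
$$
\langle F_f,\mathbb X^{-+}F_u\rangle=-\tfrac12\langle X^+F_f,X^+F_u\rangle=-(h-\ell)\langle\mathcal C_\lambda f,u\rangle .
$$
Here $\mathcal C_\lambda f(\vartheta_0)$ is the Riemann sum of
$$
3\pi\int\delta_T(c_\lambda\Delta)\,\chi_\kappa(\Delta)^2\,\big(\omega(\vartheta_0)-\tfrac14\Delta\big)\tilde\Delta_f\;d\vartheta_1d\vartheta_2,\qquad\delta_T(x)=\frac{2\sin^2(Tx/2)}{\pi Tx^2},
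$$
taken over umklapp quadruples, and $\chi_\kappa$ is the cutoff defining $A_r$.

The mesh of this sum is $o(1/T)$, and $\kappa T\to\infty$. By Lemma 6(i), $\mathcal C_\lambda f$ is uniformly bounded and converges to $\mathcal Cf$ wherever $\sin\vartheta_0\ne0$. Thus it converges in $L^2$. For $K=q=0$ we have proved
$$
\langle f,g_{j+1}-g_j\rangle=-h\,\langle f,(iqv+\mathcal C+\gamma)g_j\rangle+o(h), \tag{18}
$$
uniformly in $j$.

For general $K=O(\varepsilon)$, we test with $e^{-t_j\mathcal L_0/\varepsilon}F_f$, and define $g_j$ after undoing the interaction picture. By time translation we may take $t_j=0$ in the following comparisons with the case $K=0$.

- The amplitudes of $A_rF_f$ change by $O(\varepsilon/\kappa)$. So (16) and (17) remain valid.
- The symbols in $\mathcal Z$ change by $O(\lambda^{3/2}/\kappa)$. So $\mathcal Z$ remains negligible in (17).
- In $\langle F_f,\mathbb X^{-+}F_u\rangle$, keep the argument of $u$ fixed and absorb the shift $K$ in another leg. The double time integral changes by $O(hTD_T)$. Lemma 6(i) and (6) give $\int|\mathsf b|D_T\lesssim1$ and $\int D_T\le CT^{1/2}$. So the matrix element changes by $\lesssim h^2\|u\|$.
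- The free flow over one step multiplies the component of degree two by $1-iqvh+o(h)$.

This gives (18) in general.

By (18), every weak limit of the $g_j$ solves $\partial_tg_t=-(iqv+\mathcal C+\gamma)g_t$ with $g_0=g$. The generator is bounded, so the solution is unique. Together with (14), this proves the theorem for $P_s$ at the times $t_j$. Intermediate times follow from $\|P_sF_g-F_g\|\lesssim h^{1/2}$ for $s\le h/\varepsilon$.

### 4.8. Noise on the momenta only

Let $P^p_s$ be the semigroup of (2). Its generator has the expansion (4) with the additional term
$$
\tfrac12\varepsilon\gamma\sum_\vartheta a^*_{\vartheta+\pi}a_\vartheta . \tag{19}
$$
Call an angle *soft* if $|\sin\vartheta|\le\lambda^{3/2}$. Let $\Pi$ project on the states with no soft phonon. On the range of $\Pi$, the integral of (19) over one step, in the interaction picture, is $\lesssim\lambda^{1/2}$. Comparing the expansions (8), we get on degree at most $M$
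$$
\|(P^p_{h/\varepsilon}-P_{h/\varepsilon})\Pi\|\lesssim h^{3/2},\qquad\|P^p_{h/\varepsilon}-P_{h/\varepsilon}\|\lesssim h. \tag{20}
$$

Next we show that soft phonons are rarely created. We use (9) in the original Fock space, and consider the vertices with a soft outgoing leg.

- For type $3\to1$ the symbol is $O(\lambda^{3/2}+|\Delta|)$. The size is $\lesssim\lambda\kappa^{1/2}$.
- For types $1\to3$ and $2\to2$, apply (6) to the other two daughters, respectively to the incoming pair. In both cases $|E|\le C(|\sin(Q/2)|+\lambda^{3/2})$. The squared Hilbert–Schmidt norm of the integral over $I$ is at most $C\lambda^2\lambda^{3/2}|I|^{3/2}$. The size is $\lesssim\lambda^{5/4}$.
- In $\mathcal Z$, the $2\to2$ terms contribute $\lesssim h\kappa^{-1}\lambda^{3/4}$. The $1\to1$ terms do not change whether a phonon is soft.

Thus $(1-\Pi)U_j\Pi$ is negligible. Since $\|(1-\Pi)F_g\|\le C\lambda^{3/4}$, we obtain $\|(1-\Pi)\psi_{t_j/\varepsilon}\|\lesssim h^{1/2}$. We now telescope, using that $P^p_s$ is a contraction, Proposition 3 and (20):
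$$
\|P^p_{t_j/\varepsilon}F_g-\psi_{t_j/\varepsilon}\|\le\sum_{i<j}\|(P^p_{h/\varepsilon}-P_{h/\varepsilon})\psi_{t_i/\varepsilon}\|\lesssim h^{1/2}.
$$
Intermediate times are treated as before. This completes the proof of Theorem 1. ∎

## 5. Energy current correlation and conductivity

The total energy current is $\mathcal J=-\frac12\sum_x(p_x+p_{x+1})V'(r_x)$. Its correlation under the dynamics (2) is
$$
C_{\lambda,\gamma}(s)=L^{-1}\,\mathbb E[\mathcal J(s)\mathcal J(0)] .
$$

**Corollary 5.** *For all $\gamma>0$ and $t\ge0$,*
$$
\lim_{\lambda\to0}C_{\lambda,\gamma}(t/\lambda^2)=e^{-\gamma t}\,C_{\rm kin}(t),\qquad C_{\rm kin}(t)=\langle v,e^{-t\mathcal C}v\rangle .
$$
*For all $\sigma>0$,*
$$
\lim_{\lambda\to0}\lambda^2\int_0^\infty e^{-\sigma\lambda^2s}C_{\lambda,\gamma}(s)\,ds=\langle v,(\sigma+\gamma+\mathcal C)^{-1}v\rangle .
$$

*Proof.* The harmonic part of $\mathcal J$ is $-\frac12\sum_nw_nw_{n+1}=\sqrt L\,W_0^\varepsilon(v,0)$. The rest has $L^2$ norm $O(\lambda\sqrt L)$. The first limit follows from Theorem 1, and the second by dominated convergence. ∎

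Lukkarinen and Spohn [13] proved that $t^{3/5}C_{\rm kin}(t)$ converges to a constant $c_*\in(0,\infty)$ as $t\to\infty$. Their result thus becomes a statement about the chain:
$$
\lim_{t\to\infty}\ \lim_{\gamma\to0}\ \lim_{\lambda\to0}\ t^{3/5}\,C_{\lambda,\gamma}(t/\lambda^2)=c_* .
$$
Correspondingly, the limiting Green–Kubo integral diverges as $c_*\Gamma(2/5)(\sigma+\gamma)^{-2/5}$ when $\sigma+\gamma\to0$. Without the quartic force it would diverge as $(\sigma+\gamma)^{-1}$.

## 6. Appendix

**Lemma 6.** *Fix $\vartheta_0$ and put $s_0=|\sin\vartheta_0|$. Measures refer to $(\vartheta_1,\vartheta_2)$, and $e>0$ is arbitrary.*

*(i) For umklapp quadruples, $s_0|\{|\Delta|\le e\}|\le Ce$. If $s_0\ne0$, then $0$ is a regular value of $\Delta$.*

*(ii) For umklapp quadruples, measurable $S\subset\mathbb T$ and $0<\beta\le1$,*
$$
s_0^2\,\big|\{|\Delta|\le e\}\cap\{\vartheta_1\in S\text{ or }|\cos\vartheta_2-\cos\vartheta_3|\le\beta\}\big|\le Ce\big(|S|/\beta+\beta^{1/2}\big).
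$$

*(iii) For normal quadruples, $s_0|\{|\Delta|\le e\}|\le Ce\log(2+1/e)$.*

*Proof.* (i) We have $\partial_i\Delta=2(\cos\vartheta_i-\cos\vartheta_3)$. If $|\nabla\Delta|\le\beta$, then up to a permutation and errors $O(\beta^{1/2})$, the triple $(\vartheta_1,\vartheta_2,\vartheta_3)$ equals $(\vartheta,\vartheta,\vartheta)$ or $(\vartheta,\vartheta,-\vartheta)$. Its sum is fixed, so it lies in one of a bounded number of discs of radius $C\beta^{1/2}$.

In the first case $\vartheta_0=\pi-3\vartheta$ and $|\Delta|=2|3\sin\vartheta+\sin3\vartheta|\ge\frac43s_0$. In the second case $|\Delta|=4s_0$. Both relations hold up to $O(\beta^{1/2})$. Hence
$$
|\nabla\Delta|\ge cs_0^2\quad\text{on }\{|\Delta|\le cs_0\}. \tag{21}
$$
A level curve of $\Delta$ consists of a bounded number of monotone arcs. Its length within the discs is therefore $O(\beta^{1/2})$. Summing over dyadic $\beta\ge cs_0^2$, the integral of $|\nabla\Delta|^{-1}$ along the curve is at most $C/s_0$. The coarea formula [9] gives (i) for $e\le cs_0$. For larger $e$ the bound is trivial.

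(ii) If $e\ge cs_0$, drop the condition on $\Delta$. The remaining set has measure at most $|S|+C\beta^{1/2}$. If $s_0^2\le C\beta$, use (i).

In the remaining case, the region $|\cos\vartheta_2-\cos\vartheta_3|>\beta$ has measure at most $Ce|S|/\beta$, by integration in $\vartheta_2$. On $\{|\Delta|\le cs_0\}$ we have $|\sin\frac12(\vartheta_2+\vartheta_3)|\ge cs_0$, since otherwise $|\Delta|$ would be close to $4s_0$. In the complementary region, therefore, $|\vartheta_2-\vartheta_3|\le C\beta/s_0$. By (21), the derivative of $\Delta$ at fixed $\vartheta_2-\vartheta_3$ is at least $cs_0^2$ in modulus there. So this region has measure at most $Ce\beta/s_0^3\le Ce\beta^{1/2}/s_0^2$.

(iii) The three angles in (10) add up to $\vartheta_0$ modulo $\pi$. So one of the three sines is at least $s_0/3$ in modulus. Integrate over the other two angles. ∎

**Lemma 7.** *Let $\mathsf T$ be the increasing map which carries the standard Gaussian to the density proportional to $e^{-V}$, and let $m=1/\mathsf T'$. Then $m\ge1$. There are even polynomials $m_j$, with $m_0=1$ and $m_1=\frac34(z^2+1)$, such that for every $J$ the function $m-\sum_{j<J}\lambda^jm_j$ and its derivative are bounded by $C_J\lambda^J(1+|z|)^{C_J}$.*

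*Proof.* By Caffarelli's theorem [4], the monotone transport from the standard Gaussian to $e^{-V}$ is a contraction when $V''\ge1$. Thus $m\ge1$ and $|\mathsf T(z)|\le|z|$.

Differentiating the equality of the distribution functions gives $\partial_\lambda\mathsf T=-u(\mathsf T)$ and $\partial_\lambda m=m\,u'(\mathsf T)$. Here $u$ is the odd function
$$
u(r)=\tfrac14\int_0^\infty\big[(r+x)^4-\mathbb E\,r_0^4\big]\,e^{V(r)-V(r+x)}\,dx .
$$
For $r\ge0$ the exponential is at most $e^{-x^2/2}$. So all derivatives of $u$ in $(\lambda,r)$ grow at most polynomially, uniformly in $\lambda\in[0,1]$.

For $z\ge0$, $m(z)$ is the ratio of $\int_0^\infty e^{-zx-x^2/2}dx$ to $\int_0^\infty e^{V(\mathsf T(z))-V(\mathsf T(z)+x)}dx$. Hence $m\le C(1+|z|^3)$. Taylor's formula in $\lambda$ now gives the expansion and the bounds.

Finally, $V'u-u'=\frac14(r^4-\mathbb E\,r_0^4)$. By induction, each Taylor coefficient $u_j$ is a solution of polynomial growth of an equation $ru_j-u_j'=\text{polynomial}$. It is therefore a polynomial. In particular $u_0=\frac14(r^3+3r)$, which gives $m_1$. ∎
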